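\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{2D models with non-abelian continuous symmetry: exponential decay for
singular and hard-core interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential decay of order-parameter correlations in 2D nearest
neighbour systems with a compact semisimple symmetry group. The interaction
need only be measurable and bounded below, and it may take the value $+\infty$.
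The result covers periodic boundary conditions and all equilibrium states. In
particular, the constrained $O(N)$ model of Patrascioiu and Seiler is massive for
every $N\geq3$ and every constraint, contrary to their prediction. For $N=2$ we
show that zero boundary conditions give rotation-invariant states.
\end{abstract}

\section{Introduction and results}

\subsection{The decay problem: an overview}

We study spin systems on $\Z^{2}$ whose interaction is invariant under a compact
connected Lie group $G$. The spins $\phi_{x}$ take values in a compact metric
space $S$. The group acts on $S$ continuously and preserves a Borel probability
measure $d\phi$. The formal Gibbs weight is
\begin{equation}
\prod_{\langle x,y\rangle}W(\phi_{x},\phi_{y}),\qquad W=e^{-U},\label{weight}
\end{equation}
where the product is over nearest neighbour bonds. We assume only that
$W:S\times S\to[0,1]$ is measurable, symmetric, not almost everywhere zero, and
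that $W(gs,gt)=W(s,t)$ for all $g\in G$.

The main examples have $S=\mathbb{S}^{N-1}$ and $G=SO(N)$. The weight
$e^{\beta(s\cdot t-1)}$ gives the standard $O(N)$ model. The weight
\begin{equation}
W(s,t)=e^{\beta(s\cdot t-1)}\,\one\{s\cdot t\geq\cos\theta\},\qquad
\beta\geq0,\ \theta>0,\label{PS}
\end{equation}
gives the \emph{constrained} model, in which neighbouring spins never differ by
an angle larger than $\theta$.

For smooth interactions, the absence of symmetry breaking and power-law upper
bounds on correlations go back to \cite{MW,DS,MS}. Ioffe, Shlosman and Velenik
\cite{ISV} removed the smoothness assumption. For the circle a power law is the
best possible bound \cite{FS}. For $N\geq3$, Polyakov \cite{Po} predicted
exponential decay at all temperatures. His prediction was recently proved for
the standard $O(N)$ model in a preprint of OpenAI \cite{OAI}, and by Ding, Huang
and Yang \cite{DHY}. Oshikawa \cite{Os} obtained decay faster than any power for
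the $\mathbb{RP}^{2}$ model.

The best known argument against Polyakov's prediction concerned a different
model, namely (\ref{PS}). Patrascioiu and Seiler \cite{PS1,PS2} argued, by
percolation considerations, that for small $\theta$ it is massless for every
$N\geq2$. Aizenman \cite{A} proved that they were right for $N=2$, at every
temperature. As far as we know, for $N\geq3$ the question has remained open, and
the recent results do not apply to weights that are irregular or vanish. Hard
cores pose a real difficulty. They allow boundary conditions that freeze the
system, and \cite[Theorem 4]{ISV} uses such conditions to break the symmetry.
Thus one cannot count on estimates that are uniform in the boundary condition.

\subsection{Exponential decay for singular interactions}

Our main result is that a semisimple symmetry forces exponential decay, however
singular the interaction is. To exclude frozen states we impose a bound on local
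densities. Write $\Lambda_{n}=\{x:\|x\|_{\infty}\leq n\}$, and let
$\langle\cdot\rangle$ denote expectation.

\begin{definition}
A probability measure is \emph{$K$-tame in $\Lambda\subset\Z^{2}$} if it
satisfies the DLR equations for (\ref{weight}) in finite subsets of $\Lambda$,
and if for every finite $V\subset\Lambda$ the law of $\phi_{V}$ has a density at
most
\begin{equation}
K^{|V|}\prod_{\langle x,y\rangle\subset V}W(\phi_{x},\phi_{y}).\label{tame}
\end{equation}
\end{definition}

\begin{theorem}
\label{main}Suppose that:
\begin{itemize}
\item the group $G$ is semisimple;
\item $\pi$ is a finite-dimensional unitary representation of $G$ without
non-zero invariant vectors;
\item $F$ is a bounded measurable function of the spins in a finite set $V$, with
$F(g\phi)=\pi(g)F(\phi)$ for all $g\in G$.
\end{itemize}
Then for every $n$ and every measure that is $K$-tame in $\Lambda_{n}$,
\begin{equation}
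\Big\langle\,\big|\langle F\mid\phi_{\Lambda_{n}^{c}}\rangle\big|\,\Big\rangle
\leq C\|F\|_{\infty}\,e^{-cn}.\label{decay}
\end{equation}
The constant $c>0$ depends only on the model, $K$ and $\pi$, and $C$ depends in
addition on $V$.
\end{theorem}

In particular, $|\langle FH\rangle|\leq C\|F\|_{\infty}\|H\|_{\infty}e^{-cn}$
for every function $H$ of the spins outside $\Lambda_{n}$. The next theorem shows
that the usual states are tame.

\begin{theorem}
\label{states}In each of the following cases the measures are $K$-tame, with $K$
depending only on $W$:
\begin{itemize}
\item[(a)] all Gibbs measures, if $\inf W>0$;
\item[(b)] the Gibbs measures on square tori of even side, for every $W$;
\item[(c)] all equilibrium states, for every $W$. By this we mean the
translation-invariant Gibbs measures whose relative entropy in $\Lambda_{n}$,
with respect to the measure with free boundary condition, is $o(n^{2})$;
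\item[(d)] the Gibbs measures in finite domains with free, periodic or constant
boundary conditions, if $S=\mathbb{S}^{N-1}$, $N\geq2$, and $W$ is a
non-decreasing function of $s\cdot t$.
\end{itemize}
Thermodynamic limits of these measures are $K$-tame in $\Z^{2}$.
\end{theorem}

The conclusion (\ref{decay}) fails for the circle, by \cite{FS,A}. It does not
extend to $G$-invariant observables either, since these may undergo a
first-order transition \cite{ES}. We make no claim about Gibbs states that are
not tame, and our estimate of $c$ is far from the expected value.

The proof has three steps. First we remove the singular part of the interaction
by the percolation expansion of \cite{ISV}. Next we integrate out the cells of
coarser and coarser grids. An identity for non-commuting rotations shows that
each such step lowers the Fisher information of a slow twist, until it is small.
Finally we introduce block spins, a two-dimensional version of the layer angles
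of \cite{DS,ISV}, and show that they are at high temperature.

That non-commutativity lowers the stiffness from scale to scale is Polyakov's
idea. To our understanding it also underlies \cite{OAI}, and we claim no priority
for it. The use of chessboard estimates to control hard cores comes from
Mi\l o\'s and Peled \cite{MP}.

\subsection{The constrained model}

For a unit vector $s$, call $\arcsin s^{1}$ its latitude. Call a site
\emph{polar} if the latitude of its spin exceeds $\theta$ in absolute value. A
$*$-path is a path that may also use diagonal steps.

\begin{theorem}
\label{constr}Let $N\geq3$ and let $W$ be a non-decreasing function of $s\cdot t$,
for instance (\ref{PS}) with any $\beta$ and $\theta$. In every thermodynamic
limit with free, periodic or constant boundary conditions,
\[
|\langle\phi_{x}\cdot\phi_{y}\rangle|\leq Ce^{-c|x-y|}.
\]
Suppose in addition that $W=0$ at angles larger than $\theta<\pi/2$, and that the
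boundary conditions are free or periodic. Then the probability that $x$ and $y$
are joined by a $*$-path of polar sites is at most $Ce^{-c|x-y|}$, and the
non-polar sites percolate almost surely.
\end{theorem}

The scenario of \cite{PS1,PS2} rests on the opposite picture, in which the
equatorial belt does not percolate and the polar clusters have infinite mean
size.

\subsection{Zero boundary conditions for the circle}

It was asked in \cite{ISV} whether the constrained model with $N=2$ and zero
boundary condition has rotation-invariant limit states. By
Theorem~\ref{states}(d) and the following by-product of our first step, it does.

\begin{theorem}
\label{abelian}For any compact connected $G$, every measure that is $K$-tame in
$\Z^{2}$ is $G$-invariant.
\end{theorem}

Closely related delocalization results for real-valued surfaces are in
\cite{MP,CP}.

\section{Proofs}

\subsection{Theorem \ref{main}: removing the singularities}\label{s:sing}

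This subsection does not use semisimplicity. Constants denoted by $C$ may depend
on the model and on $K$, but not on any length scale. We assume $K\geq1$.

\subsubsection{Integrating out the even sites}

Integration over an even site gives its four neighbours the weight
\[
w(s_{1},\dots,s_{4})=\int\prod_{i=1}^{4}W(s_{i},t)\,dt\in[0,1].
\]
This weight is $G$-invariant. Since $W(gs,t)=W(s,g^{-1}t)$ and $G$ acts
continuously on $L^{1}(S)$, the map $\gamma\mapsto w(\gamma s)$ is continuous on
$G^{4}$ for each $s\in S^{4}$.

The odd sites form a square lattice, whose plaquettes correspond to the even
sites. In Subsections \ref{s:sing}--\ref{s:blocks} and \ref{s:ab}, $\Z^{2}$ means
this lattice, with the sup norm. We replace $F$ by its conditional expectation
given the odd spins. This is again a local covariant function, of no larger norm.

The original box contains a centred square of the new lattice of radius at least
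$n/2-2$. We work in a centred square $Q^{*}$ inside it, to be specified later.
There the spins satisfy the DLR equations for the plaquette weights $w_{z}$.

Let $A$ be a set of plaquettes of $Q^{*}$, and let $f_{z}\geq0$ be functions of
their corners. Apply (\ref{tame}) to the corresponding even sites and their
neighbours, and integrate over the even sites. Each odd site lies in at most four
plaquettes, so the generalized H\"older inequality \cite{Fi} gives, after renaming
$K^{5}$ as $K$,
\begin{equation}
\Big\langle\prod_{z\in A}f_{z}\Big\rangle\leq\prod_{z\in A}K\|f_{z}w\|_{L^{4}(S^{4})}.
\label{T}
\end{equation}

\subsubsection{The expansion}

Let $B_{t}$ be the open ball of radius $t$ about the identity, for a bi-invariant
metric on $G^{4}$. Choose a smooth conjugation-invariant probability density
$k_{t}$ supported in $B_{t}$, and put
\[
w^{t}(s)=\inf_{\gamma\in B_{t}}w(\gamma s),\qquad
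\psi(s)=\int w^{t}(\gamma s)^{1/4}k_{t}(\gamma)\,d\gamma.
\]
The function $\psi$ is $G$-invariant. It is smooth along the orbits of $G^{4}$,
with bounded derivatives of each order. Moreover $w^{2t}\leq\psi^{4}\leq w$, and
$w^{2t}\to w$ pointwise as $t\to0$. We can therefore fix $t$ so that
\[
p:=K\|w-\psi^{4}\|_{4}\leq1/(18e^{2}).
\]

Given the spins, declare each plaquette $z\subset Q^{*}$ \emph{regular} with
probability $\psi_{z}^{4}/w_{z}$ and \emph{singular} otherwise, independently.
Let $\omega$ be the set of singular plaquettes. Given $\omega$, the spins are
Gibbs for the weights $\psi_{z}^{4}$ on regular plaquettes and
$w_{z}-\psi_{z}^{4}$ on singular ones.

Connect the four corners of every singular plaquette. The resulting components,
including single sites, are the \emph{clusters}. In each cluster choose a
\emph{root}, a site of largest norm. Let $R_{z}$ be one plus the largest diameter
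of a cluster containing a corner of $z$. Let $\chi_{z}=1/\psi_{z}$ for regular
$z$ and $\chi_{z}=1$ otherwise. For an integer $\ell$, to be chosen later, put
\[
y_{z}=\chi_{z}^{4}\,e^{\min(R_{z},\ell)}\geq1.
\]

\begin{lemma}
\label{mom}If the plaquettes of $A$ are at mutual distance larger than $2\ell$,
then $\langle\prod_{z\in A}y_{z}\rangle\leq C_{0}^{|A|}$, where $C_{0}=2e(1+K)$.
\end{lemma}

\begin{proof}
Let $j=\lceil(\min(R_{z},\ell)-1)/2\rceil$. There is a chain of $j$ distinct
singular plaquettes, each touching the next, the first of which touches $z$. The
number of possible chains of length $j$ is at most $9^{j}$, and
\[
y_{z}\leq\big(1+\one\{z\text{ regular}\}\psi_{z}^{-4}\big)
\sum_{j=0}^{\ell}e^{2j+1}\sum_{\text{chains of length }j}
\one\{\text{the chain is singular}\}.
\]
Chains attached to different $z\in A$ are disjoint. Multiply these bounds, average
over $\omega$, and use (\ref{T}). A singular plaquette contributes at most $p$, and
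a factor $\one\{z\text{ regular}\}\psi_{z}^{-4}$ at most $K$. It remains to sum a
geometric series of ratio $9e^{2}p\leq1/2$.
\end{proof}

\subsubsection{Twists}

Fix $\omega$. A \emph{twist} is a map $\gamma:\Z^{2}\to G$, acting on
configurations by
\[
(\gamma\phi)_{x}=\gamma(\text{root of the cluster of }x)\,\phi_{x}.
\]
Twists rotate clusters rigidly, so they preserve all singular weights.

For a square $Q\subset Q^{*}$, let $\Gamma_{Q}$ be the group of twists that move
only the clusters contained in the interior of $Q$. It is a finite power of $G$.
Put $\Psi_{Q}=\prod\psi_{z}^{4}$, the product being over the regular $z\subset Q$.
By the DLR equations, the conditional expectation given $\omega$ and all
$\Gamma_{Q}$-invariant functions is
\begin{equation}
\E^{Q}H=\frac{\int_{\Gamma_{Q}}H(\gamma\phi)\Psi_{Q}(\gamma\phi)\,d\gamma}
{\int_{\Gamma_{Q}}\Psi_{Q}(\gamma\phi)\,d\gamma}.\label{orbit}
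\end{equation}
This is an integral against a smooth density on a compact Lie group.

For $X$ in the Lie algebra and $f:\Z^{2}\to\R$, let
$D_{f}^{X}H(\phi)=\frac{d}{dt}H(e^{tfX}\phi)|_{t=0}$. Operators with the same $X$
commute, and $D_{1}^{X}\psi_{z}=0$. Hence, for regular $z$ and fixed $X$,
\begin{equation}
\big|(D_{f}^{X})^{2}\log\psi_{z}^{4}\big|\leq C\chi_{z}^{2}\,
(\operatorname{osc}_{z}f)^{2},\label{second}
\end{equation}
where the oscillation is over the roots of the clusters of the corners of $z$. If
$R_{z}\leq\ell$, the right side is at most $C(\Lip f)^{2}y_{z}^{1/2}$.

\subsection{Theorem \ref{main}: the cost of a slow twist}

Now let $G$ be semisimple. Its universal cover is compact, so we may assume that
$G$ is simply connected. The Lie algebra is spanned by the $\mathfrak{su}(2)$
subalgebras attached to the roots of $G$. Fix one of them and a basis
$X_{1},X_{2},X_{3}$ of it, normalized so that $D_{f}^{i}=D_{f}^{X_{i}}$ satisfy
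\begin{equation}
[D_{f}^{i},D_{g}^{j}]=\sum_{l}\epsilon_{ijl}D_{fg}^{l}.\label{comm}
\end{equation}

Introduce the scales
\[
\ell_{1}=\ell,\qquad\ell_{k+1}=\ell_{k}^{8},\qquad L=\ell_{J}.
\]
The lines on which a coordinate is divisible by $\ell_{k}$ cut the plane into
closed squares, the \emph{$k$-cells}. A cluster that misses these lines lies in
the interior of one $k$-cell, and we call it \emph{$k$-inner}. It is then also
$(k+1)$-inner. For a cell $c$ put
\[
Z_{c}(\phi)=\int_{\Gamma_{c}}\Psi_{c}(\gamma\phi)\,d\gamma.
\]
This function depends only on the spins in $c$ and is invariant under global
rotations.

Throughout this subsection $Q$ is a square of side $20L$ made of $J$-cells, and
\emph{every cluster meeting $Q$ has diameter less than $\ell$}. We write
$\E=\E^{Q}$ and
\[
m=L^{-2}\sum_{z\subset Q}\E y_{z}\geq1.
\]
Let $\rho_{0}=\Psi_{Q}$, and for $k\geq1$ let $\rho_{k}=\prod Z_{c}$, the product
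being over the $k$-cells of $Q$. Up to normalization, $\rho_{k}$ is the marginal
density obtained by integrating out the $k$-inner clusters. Let $\E_{k}$ be the
corresponding conditional expectation.

\begin{proposition}
\label{stiff}For every $\delta>0$ there is $J$ such that the following holds for
all large $\ell$. If $\Lip h\leq1/L$, and $h$ vanishes outside $Q$ and within
distance $L$ of $\partial Q$, then
\[
\sum_{i=1}^{3}\E\big(D_{h}^{i}\log\rho_{J}\big)^{2}\leq\delta m.
\]
\end{proposition}

We begin with some general remarks. Let $P$ be a product of $j\leq3$ operators
$D_{f}^{i}$. Since $\Psi_{c}$ is a product of fourth powers, $P\Psi_{c}$ vanishes
wherever $\Psi_{c}$ does. Invariance of Haar measure then gives, for a $k$-cell
$c$,
\begin{equation}
PZ_{c}/Z_{c}=\E_{k}[P\Psi_{c}/\Psi_{c}],\qquad
P\rho_{k}/\rho_{k}=\E_{k}[P\rho_{0}/\rho_{0}].\label{proj}
\end{equation}
Suppose that the functions $f$ in $P$ are bounded by $1$ at the roots of the
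clusters meeting $c$. By Leibniz' rule,
$|P\Psi_{c}|\leq C\Psi_{c}(\sum_{z\subset c}\chi_{z})^{j}$. Together with
(\ref{proj}) and Jensen's inequality, this gives
\begin{equation}
|P\log Z_{c}|\leq C\,\E_{k}\Big(\sum_{z\subset c}\chi_{z}\Big)^{j}.\label{crude}
\end{equation}
The same bound holds for $\log(Z_{c}+\eta)$, uniformly in $\eta>0$, and similarly
for a single plaquette. Since $\E\chi_{z}^{4}<\infty$, all integrations by parts
below are justified by adding $\eta$ under the logarithms and letting $\eta\to0$.

\subsubsection{A bound on mixed second derivatives}

Let $B\subset Q$ be a cell, of side $\ell'$. Let $\mathcal{C}_{B}$ consist of the
functions $f$ with $\Lip f\leq1/\ell'$ that vanish outside $B$ and within distance
$\ell$ of $\partial B$. They satisfy $|f|\leq1$, and they move only clusters in
the interior of $B$. Put $m_{B}=(\ell')^{-2}\sum_{z\subset B}\E y_{z}\geq1$.

\begin{lemma}
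\label{mixed}For $f,g\in\mathcal{C}_{B}$ and all $i,j,k$,
\[
\E\big(D_{g}^{j}D_{f}^{i}\rho_{k}/\rho_{k}\big)^{2}\leq Cm_{B}.
\]
\end{lemma}

\begin{proof}
By (\ref{proj}) it suffices to treat $k=0$. Let $D=D_{f}^{i}$ and
$s=D\log\rho_{0}$. By (\ref{second}) and Minkowski's inequality,
$\E(Ds)^{2}\leq Cm_{B}$. Integration by parts gives $\E s^{4}=-3\E[s^{2}Ds]$, so
$\E s^{4}\leq9\E(Ds)^{2}\leq Cm_{B}$.

Let $\Omega$ be the smooth function $\sqrt{\rho_{0}}$, normalized in
$L^{2}(\Gamma_{Q})$. We have $D\Omega=\frac12s\,\Omega$ and
$D^{2}\Omega=(\frac14s^{2}+\frac12Ds)\Omega$. Hence both $\|D\Omega\|$ and
$\|D^{2}\Omega\|$ are at most $\alpha=Cm_{B}^{1/2}$.

Let $\beta<\infty$ be the supremum of $\|DD'\Omega\|$ over all $D=D_{f}^{i}$ and
$D'=D_{g}^{j}$ with $f,g\in\mathcal{C}_{B}$. These operators are skew-symmetric, so
\[
\|DD'\Omega\|^{2}=(D'^{2}\Omega,D^{2}\Omega)+([D,D']D'\Omega,D\Omega)
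+(DD'\Omega,[D,D']\Omega).
\]
By (\ref{comm}), $[D,D']$ is zero or $\pm D_{fg}^{l}$, and
$fg/2\in\mathcal{C}_{B}$. Thus $\beta^{2}\leq\alpha^{2}+4\alpha\beta$, and
$\beta\leq5\alpha$. Finally,
\[
\frac{D'D\rho_{0}}{\rho_{0}}=2\frac{D'D\Omega}{\Omega}
+\frac12(D\log\rho_{0})(D'\log\rho_{0}),
\]
and both terms have second moment at most $Cm_{B}$.
\end{proof}

\subsubsection{The non-abelian identity}

For a $k$-cell $c\subset Q$, with $u=\log Z_{c}$, define
\[
\kappa_{c}(f,h)=-\sum_{i}\E\,D_{f}^{i}D_{h}^{i}u,\qquad
T_{c}(f,g,h)=\sum_{i,j,l}\epsilon_{ijl}\,\E\,D_{f}^{i}D_{g}^{j}D_{h}^{l}u.
\]
The form $\kappa_{c}$ vanishes if either argument is constant. Let $x_{c}$ be the
lower left corner of $c$.

\begin{lemma}
\label{ward}For all $f,g,h$,
\[
\big|T_{c}(f,g,h)+2g(x_{c})\kappa_{c}(f,h)\big|
\leq C\ell_{k}^{7}\,\Lip f\,\Lip g\,\Lip h\sum_{z\subset c}\E y_{z}.
\]
\end{lemma}

\begin{proof}
Global invariance means that $D_{1}^{i}u=0$, so $T_{c}(f,g,1)=0$. By (\ref{comm}),
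$D_{1}^{j}D_{h}^{l}u=\sum_{r}\epsilon_{jlr}D_{h}^{r}u$. Since
$\sum_{j,l}\epsilon_{ijl}\epsilon_{jlr}=2\delta_{ir}$, we obtain
\[
T_{c}(f,1,h)=-2\kappa_{c}(f,h).
\]
In the same way,
\[
D_{1}^{i}D_{g}^{j}D_{h}^{l}u=\sum_{r}\big(\epsilon_{ijr}D_{g}^{r}D_{h}^{l}u
+\epsilon_{ilr}D_{g}^{j}D_{h}^{r}u\big).
\]
Contracting with $\epsilon_{ijl}$ turns the two terms into
$\pm2\sum_{r}D_{g}^{r}D_{h}^{r}u$, so $T_{c}(1,g,h)=0$. By trilinearity,
\[
T_{c}(f,g,h)+2g(x_{c})\kappa_{c}(f,h)
=T_{c}\big(f-f(x_{c}),\,g-g(x_{c}),\,h-h(x_{c})\big).
\]
The roots involved lie within distance $2\ell_{k}$ of $x_{c}$. Now use
(\ref{crude}) and
$(\sum_{z\subset c}\chi_{z})^{3}\leq\ell_{k}^{4}\sum_{z\subset c}y_{z}$.
\end{proof}

\subsubsection{Proof of Proposition \ref{stiff}}

For $1\leq k\leq J$ let $s_{k}$ be the vector with components
$D_{h}^{i}\log\rho_{k}$, and let $I_{k}=\E|s_{k}|^{2}$. By (\ref{proj}),
$s_{k+1}=\E_{k+1}s_{k}$. Consequently
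\begin{equation}
I_{k}-I_{k+1}=\E|s_{k}-s_{k+1}|^{2}\geq0.\label{mart}
\end{equation}
Integration by parts gives $I_{k}=\sum_{c}\kappa_{c}(h,h)$, the sum being over the
$k$-cells of $Q$. For $D=D_{h}^{i}$, (\ref{proj}) and Jensen's inequality give
$-D^{2}\log Z_{c}\leq\E_{k}[-D^{2}\log\Psi_{c}]$. Hence by (\ref{second}),
\begin{equation}
\kappa_{c}(h,h)\leq CL^{-2}\sum_{z\subset c}(\E y_{z})^{1/2},\qquad\text{and so}
\qquad I_{k}\leq Cm.\label{upper}
\end{equation}

Fix a small $\tau>0$ and $k<J$. Write $\ell'=\ell_{k+1}$, and assume $\ell$ so
large that $\tau\ell'\geq3\ell_{k}$. For each $(k+1)$-cell $B\subset Q$ choose two
cutoffs $\eta_{B},g_{B}$ with values in $[0,1]$. They vanish outside $B$, have
Lipschitz constant at most $1/(\tau\ell')$, and satisfy
\begin{align*}
\eta_{B}(x)&=0\ \text{ if }\operatorname{dist}(x,\partial B)\leq\tau\ell', &
\eta_{B}(x)&=1\ \text{ if }\operatorname{dist}(x,\partial B)\geq2\tau\ell',\\
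g_{B}(x)&=0\ \text{ if }\operatorname{dist}(x,\partial B)\leq3\tau\ell', &
g_{B}(x)&=1\ \text{ if }\operatorname{dist}(x,\partial B)\geq4\tau\ell',
\end{align*}
for $x\in B$. Put $f_{B}=(h-h(x_{B}))\eta_{B}$, so that $\Lip f_{B}\leq2/(\tau L)$.
Define a vector $A=\sum_{B}A_{B}$ by
\[
A_{B}^{l}=\sum_{i,j}\epsilon_{ijl}\,D_{g_{B}}^{j}D_{f_{B}}^{i}\rho_{k}\big/\rho_{k}.
\]

The derivatives in $A_{B}$ move only clusters in the interior of $B$. So $A_{B}$
depends only on the spins in $B$, and it is orthogonal to every function invariant
under $\Gamma_{B}$. In particular it is orthogonal to $s_{k+1}$, and to $A_{B'}$
for $B'\neq B$. Since $\tau g_{B}$ and $\tau Lf_{B}/(2\ell')$ belong to
$\mathcal{C}_{B}$, Lemma~\ref{mixed} gives
\[
\E|A|^{2}\leq C\tau^{-4}(\ell'/L)^{2}\sum_{B}m_{B}=C\tau^{-4}m.
\]
Together with (\ref{mart}), this yields
\begin{equation}
|\E[A\cdot s_{k}]|\leq C\tau^{-2}m^{1/2}(I_{k}-I_{k+1})^{1/2}.\label{cs}
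\end{equation}

On the other hand, two integrations by parts give
\[
\E[A\cdot s_{k}]=\sum_{B}\sum_{c\subset B}T_{c}(f_{B},g_{B},h).
\]
If $g_{B}(x_{c})\neq0$, then $f_{B}-h$ is constant on the roots of the clusters
meeting $c$. In that case $\kappa_{c}(f_{B},h)=\kappa_{c}(h,h)$. By
Lemma~\ref{ward} and $\ell'=\ell_{k}^{8}$,
\begin{equation}
\Big|\E[A\cdot s_{k}]+2\sum_{B}\sum_{c\subset B}g_{B}(x_{c})\kappa_{c}(h,h)\Big|
\leq C\tau^{-2}m/\ell.\label{main-id}
\end{equation}
The cells with $g_{B}(x_{c})\neq1$ contain at most $C\tau L^{2}$ plaquettes. By
(\ref{upper}) and the Cauchy--Schwarz inequality,
\begin{equation}
\sum_{B}\sum_{c\subset B}(1-g_{B}(x_{c}))\kappa_{c}(h,h)\leq C\tau^{1/2}m.
\label{layer}
\end{equation}
Combining (\ref{cs})--(\ref{layer}), we find
\[
I_{k}\leq C\tau^{1/2}m+C\tau^{-2}\big(m/\ell+m^{1/2}(I_{k}-I_{k+1})^{1/2}\big).
\]
By (\ref{mart}) and (\ref{upper}), some $k<J$ has $I_{k}-I_{k+1}\leq Cm/(J-1)$.
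Since $I_{J}\leq I_{k}$,
\[
I_{J}\leq Cm\big(\tau^{1/2}+\tau^{-2}\ell^{-1}+\tau^{-2}(J-1)^{-1/2}\big).
\]
Choose first $\tau$, then $J$, and then $\ell$. \ \rule{0.5em}{0.5em}

\subsection{Theorem \ref{main}: block spins}\label{s:blocks}

Elements of finite order are dense in $G$, so they have no common fixed vector
under $\pi$. The space of $\pi$ is therefore spanned by eigenvectors of such
elements with eigenvalues different from $1$. Taking components along finitely
many of them, we may assume that $F$ is scalar and
\begin{equation}
F(r\phi)=\lambda F(\phi),\qquad\lambda\neq1,\label{eigen}
\end{equation}
for some $r\in G$ of finite order $q$. Constants may now depend on $r$.

\subsubsection{Interpolation}

To each $a:\Z^{2}\to\Z_{q}$ we associate a Lipschitz map $g_{a}:\R^{2}\to G$ as
follows. For $j\in\Z_{q}$ fix a smooth path $p_{j}$ from $1$ to $r^{j}$, with
$p_{0}$ constant. On lattice edges put
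\[
g_{a}(v+te_{i})=r^{a_{v}}\,p_{a_{v+e_{i}}-a_{v}}(t),\qquad0\leq t\leq1.
\]
On the boundary of the unit square with lower left corner $v$, the map
$r^{-a_{v}}g_{a}$ is one of finitely many loops. Since $G$ is simply connected, we
can fix a Lipschitz filling of each loop, the constant loop being filled by a
constant. Then
\begin{equation}
g_{0}\equiv1,\qquad g_{a+1}=r\,g_{a},\label{equiv}
\end{equation}
and $g_{a}(x)$ depends only on the $a_{v}$ with $\|x-v\|_{\infty}<1$.

Let $\mathcal{K}$ be the set of maps $g_{a}g_{b}^{-1}$ with $a=b$ outside
$\Lambda_{3}$. This set is \emph{finite}, and its elements equal $1$ outside
$[-4,4]^{2}$. We claim that each $\gamma\in\mathcal{K}$ is a finite product
\begin{equation}
\gamma=e^{h_{1}Y_{1}}\cdots e^{h_{j}Y_{j}},\label{product}
\end{equation}
where the $h_{i}$ are Lipschitz functions supported in $[-5,5]^{2}$, and each
$Y_{i}$ is a basis element of one of our $\mathfrak{su}(2)$ subalgebras.

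Indeed, $\pi_{2}(G)=0$ \cite[V.7]{BD}, so $\gamma$ is homotopic to $1$ through maps
that equal $1$ outside $[-4,4]^{2}$. Subdivide the homotopy and approximate the
intermediate maps by Lipschitz ones. This writes $\gamma$ as a product of
Lipschitz maps uniformly close to $1$. Each of these has the form
(\ref{product}), by canonical coordinates of the second kind.

\subsubsection{Good blocks are typical}

Let $Q^{*}=[-(M+10)L,(M+10)L]^{2}$, with $M$ as large as possible. Then
$M\geq n/(2L)-12$. For $v\in\Lambda_{M}$ put
\[
Q_{v}=Lv+[-10L,10L]^{2},\qquad\gamma_{v}(x)=\gamma(x/L-v).
\]
Let $\rho$ be the product of $Z_{c}$ over the $J$-cells of $Q^{*}$, and let
$\varepsilon>0$ be small. Call $v$ \emph{good} for $(\phi,\omega)$ if every cluster
meeting $Q_{v}$ has diameter less than $\ell$, and
\begin{equation}
\big|\rho(\gamma_{v}\phi)/\rho(\phi)-1\big|\leq\varepsilon/2\qquad
\text{for all }\gamma\in\mathcal{K}.\label{good}
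\end{equation}
Otherwise call $v$ \emph{bad}. When these clusters are small, only the cells of
$Q_{v}$ contribute to the ratio in (\ref{good}).

\begin{lemma}
\label{peierls}Given $\varepsilon$, one can choose $J$ and $\ell$ so that the
following holds. For every $A\subset\Lambda_{M}$ whose points are at mutual
distance at least $22$, the probability that all of them are bad is at most
$\varepsilon^{|A|}$.
\end{lemma}

\begin{proof}
Put $\bar y_{v}=L^{-2}\sum_{z\subset Q_{v}}y_{z}$. We first show that for any
$\delta'>0$ we can arrange
\begin{equation}
\E^{Q_{v}}\one\{v\text{ bad}\}\leq\delta'\,\E^{Q_{v}}\bar y_{v}.\label{onebad}
\end{equation}
If a cluster of diameter at least $\ell$ meets $Q_{v}$, then
$\bar y_{v}\geq L^{-2}e^{\ell}$. As $L$ is a fixed power of $\ell$, this gives
(\ref{onebad}) for large $\ell$.

Otherwise Proposition~\ref{stiff} applies to $Q=Q_{v}$, with
$m=\E^{Q_{v}}\bar y_{v}$. Let $\Omega=\sqrt{\rho_{J}}$, normalized in
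$L^{2}(\Gamma_{Q_{v}})$, on which twists act by isometries. For a factor $e^{hY}$
in (\ref{product}), rescaled in the same way as $\gamma_{v}$,
\[
\|\Omega\circ e^{hY}-\Omega\|^{2}\leq\|D_{h}^{Y}\Omega\|^{2}
=\tfrac14\E^{Q_{v}}(D_{h}^{Y}\log\rho_{J})^{2}\leq C\delta m.
\]
By the triangle inequality, for each $\gamma\in\mathcal{K}$,
\[
\E^{Q_{v}}\Big(\sqrt{\rho(\gamma_{v}\phi)/\rho(\phi)}-1\Big)^{2}
\leq\|\Omega\circ\gamma_{v}-\Omega\|^{2}\leq C\delta m.
\]
Chebyshev's inequality and a union bound over $\mathcal{K}$ give (\ref{onebad}) if
$\delta$ is small enough.

Now condition on $\omega$ and on the functions invariant under all
$\Gamma_{Q_{v}}$, $v\in A$. The configurations in these squares become independent,
with laws (\ref{orbit}). Hence
\[
\Big\langle\prod_{v\in A}\one\{v\text{ bad}\}\Big\rangle
\leq(\delta')^{|A|}\Big\langle\prod_{v\in A}\bar y_{v}\Big\rangle
\leq(400\,C_{0}\,\delta')^{|A|},
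\]
by Lemma~\ref{mom}. Take $\delta'=\varepsilon/(400C_{0})$.
\end{proof}

\subsubsection{The conditional system}

From now on $g_{a}$ stands for the twist $x\mapsto g_{a}(x/L)$. Let $\mathcal{A}$ be
the set of $a:\Z^{2}\to\Z_{q}$ that vanish outside $\Lambda_{M}$. A cluster touching
$\partial Q^{*}$ has its root on $\partial Q^{*}$, so $g_{a}\in\Gamma_{Q^{*}}$ for
$a\in\mathcal{A}$.

We may assume $n$ so large that $V$ lies well inside $Q^{*}$. Let $\hat F$ be the
conditional expectation of $F$ obtained by integrating out the $J$-inner clusters.
Only the cells meeting $V$ enter in it. It satisfies
$\|\hat F\|_{\infty}\leq\|F\|_{\infty}$, and it satisfies (\ref{eigen}) because Haar
measure is invariant under conjugation.

Fix $(\phi,\omega)$ with $\rho(\phi)>0$, and fix $b\in\mathcal{A}$. Put
$\phi^{0}=g_{b}^{-1}\phi$, and define a law on $\mathcal{A}$ and an average by
\[
\nu(a)\propto\rho(g_{a}\phi^{0}),\qquad
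\Phi_{b}(\phi)=\sum_{a}\nu(a)\hat F(g_{a}\phi^{0}).
\]
We claim that
\begin{equation}
\E^{Q^{*}}F=\E^{Q^{*}}\Big[\frac1{|\mathcal{A}|}\sum_{b}\Phi_{b}\Big].\label{resample}
\end{equation}
To see this, integrate over an orbit of $\Gamma_{Q^{*}}$ and change variables from
$\phi$ to $\phi^{0}$ in each term:
\[
\sum_{b}\int\rho\,\Phi_{b}
=\int\sum_{b}\rho(g_{b}\phi^{0})\sum_{a}\nu(a)\hat F(g_{a}\phi^{0})
=\int\sum_{a}(\rho\hat F)(g_{a}\phi^{0})=|\mathcal{A}|\int\rho\hat F.
\]

Let $\nu'$ be the law of $a+1$ under $\nu$. By (\ref{equiv}) and global invariance,
$\nu'$ has the same weights $\rho(g_{a}\phi^{0})$, but the boundary value $1$ outside
$\Lambda_{M}$. By (\ref{eigen}), the average of $\hat F(g_{a}\phi^{0})$ under $\nu'$
is $\lambda\Phi_{b}(\phi)$. So it suffices to show that the boundary value has
little influence near the origin.

For a $J$-cell $c$, let $N_{c}$ be the set of $v\in\Z^{2}$ such that $Lv$ is at
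distance less than $L$ from the root of a cluster meeting $c$. The factor
$Z_{c}(g_{a}\phi^{0})$ depends only on $a|_{N_{c}}$. Likewise
$\hat F(g_{a}\phi^{0})$ depends only on the restrictions of $a$ to the sets $N_{c}$
with $c$ meeting $V$. There are two kinds of cells.
\begin{itemize}
\item[(i)] All clusters meeting $c$ have diameter less than $\ell$. Then $N_{c}$ has
diameter at most $3$ and contains $x_{c}/L$.
\item[(ii)] A larger cluster meets $c$. Then $N_{c}\cup\{x_{c}/L\}$ is contained in
a set that is connected by steps of length at most $3$, and whose sites are all
bad or outside $\Lambda_{M}$. Indeed, this set can be taken to consist of the $v$
with $Lv$ within distance $2L$ of $c$ or of a large cluster meeting $c$.
\end{itemize}

Let $v$ be good. Then every cell with $v\in N_{c}$ is of the first kind. So under
$\nu$ or $\nu'$, the conditional law of $a_{v}$ given the other block spins depends
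only on their values in $v+\Lambda_{3}$. To compute it, we may replace $a$ by $b$
outside $v+\Lambda_{3}$. The $q$ weights to be compared then have the form
$\rho(\gamma_{v}\phi)$ with $\gamma\in\mathcal{K}$. By (\ref{good}),
\begin{equation}
\text{each value of }a_{v}\text{ has conditional probability at least }
(1-\varepsilon)/q.\label{doeblin}
\end{equation}
By averaging, (\ref{doeblin}) also holds given any subset of the other block spins.

\subsubsection{End of the proof}

We couple $\nu$ and $\nu'$ by the exploration of van den Berg and Maes \cite{BM}.
Initially the sites outside $\Lambda_{M}$ are revealed and are called \emph{open}.
At each step, choose an unrevealed site within distance $3$ of an open site. Sample
its two values from an optimal coupling of the two conditional laws, given the
values already revealed. Call the site open if it is bad or if the two values
differ. By (\ref{doeblin}), a good site becomes open with conditional probability
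at most $\varepsilon$.

When the exploration stops, (i) and (ii) show that no set $N_{c}$ contains both a
disagreement and an unrevealed site. The two conditional laws of the unrevealed
sites therefore coincide, and we couple them identically.

By (i) and (ii) again, the two values of $\hat F$ agree unless some site within
distance $C_{V}$ of the origin is open. Such a site is joined to the complement of
$\Lambda_{M}$ by open sites, with steps of length at most $3$. Put
$j=\lfloor(M-C_{V})/3\rfloor$. We obtain
\begin{equation}
|1-\lambda|\,|\Phi_{b}(\phi)|\leq2\|F\|_{\infty}\sum_{\Gamma}\prod_{v\in\Gamma}
\min\big(1,\varepsilon+\one\{v\text{ bad}\}\big).\label{paths}
\end{equation}
The sum is over chains $\Gamma$ of $j$ distinct sites of $\Lambda_{M}$, with steps
of length at most $3$, starting within distance $C_{V}$ of the origin. The right
side does not depend on $b$.

There are at most $C_{V}'48^{j}$ chains. Each contains at least $j/43^{2}$ sites at
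mutual distance at least $22$. By Lemma~\ref{peierls}, each product in
(\ref{paths}) has expectation at most $(2\varepsilon)^{j/43^{2}}$. Choose
$\varepsilon$ so that $48(2\varepsilon)^{1/43^{2}}\leq1/2$. This fixes $J$, $\ell$
and $L$, independently of $n$, $V$ and the measure. By (\ref{resample}),
\[
\big\langle|\E^{Q^{*}}F|\big\rangle\leq C_{V}''\|F\|_{\infty}2^{-j}.
\]
The conditioning in $\E^{Q^{*}}$ includes all spins outside the original box, and
$j\geq n/(6L)-C_{V}''$. Jensen's inequality now gives (\ref{decay}).
\ \rule{0.5em}{0.5em}

\subsection{Tame states: proof of Theorem \ref{states}}

We return to the original lattice. In case (a), the DLR equation in $V$ gives
(\ref{tame}) with $K=(\inf W)^{-4}$.

In finite volume, let $Z$ be the partition function, and let $Z^{V}$ be the
partition function with all bonds meeting $V$ deleted. Since $W\leq1$, the bound
(\ref{tame}) follows from
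\begin{equation}
Z^{V}\leq K^{|V|}Z.\label{delete}
\end{equation}

\emph{Case (b).} We first bound $Z$ from below on an even torus $T$. Choose
$\eta>0$ such that $\{W\geq\eta\}$ has positive measure. This set fills $99\%$ of
some measurable rectangle $A\times B$ of positive measure. After shrinking $A$, we
may assume that for each $s\in A$ we have $W(s,\cdot)\geq\eta$ on $7/8$ of $B$.
Restrict the even spins to $A$. Each odd spin then integrates to at least
$\eta^{4}/2$ times the measure of $B$. Hence $c_{0}^{|T|}\leq Z\leq1$, with
$c_{0}=c_{0}(W)>0$.

For a plaquette $z$, let $F_{z}$ be the product of $W^{1/2}$ over its four bonds.
The product measure on $S^{T}$ is reflection positive for reflections through
sites. Apply the chessboard estimate \cite{FILS,Bi} to the functions $F_{z}$ for
$z$ in a set $P$ of plaquettes, and to the constant $1$ on the others. It gives
\begin{equation}
\int\prod_{z\in P}F_{z}\,d\phi\leq Z^{|P|/|T|}.\label{chess}
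\end{equation}
If $P$ is the set of plaquettes not meeting $V$, the left side is at least $Z^{V}$,
and $|P|\geq|T|-4|V|$. So (\ref{delete}) holds with $K=c_{0}^{-4}$.

\emph{Case (c).} Let $\Lambda$ be a box of $n\times n$ sites, with free partition
function $Z_{\Lambda}$. Embed it in the torus $T$ of side $2n$. Deleting bonds
shows that $Z\leq Z_{\Lambda}^{4}$. Apply (\ref{chess}) to the plaquettes of
$\Lambda$ not meeting $V$. This gives
\[
Z_{\Lambda}^{V}\leq Z^{((n-1)^{2}-4|V|)/4n^{2}}\leq c_{0}^{-2n}K^{|V|}Z_{\Lambda}.
\]
Thus the free measure satisfies (\ref{tame}) up to a factor $c_{0}^{-2n}$.

Let $H\geq0$ be a bounded function of $\phi_{V}$, and let $\vartheta$ be its
integral against (\ref{tame}). Place disjoint translates $H_{1},\dots,H_{j}$ in
$\Lambda$, with $j$ of order $n^{2}$. For $t>0$, expanding the product shows that
$\prod_{i}(1+tH_{i})$ has free expectation at most
$c_{0}^{-2n}(1+t\vartheta)^{j}$. For an equilibrium state, the entropy inequality
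now gives
\[
j\,\langle\log(1+tH)\rangle\leq o(n^{2})+j\log(1+t\vartheta).
\]
Let $n\to\infty$ and then $t\to0$, to get $\langle H\rangle\leq\vartheta$.

\emph{Case (d).} By rotation invariance, a constant boundary condition is
equivalent to a free one on the graph whose boundary sites are identified. So it
suffices to show that on any finite graph, adding a bond $xy$ multiplies the
partition function by at least $\bar W=\int W(s,t)\,ds>0$. Then (\ref{delete}) holds
with $K=\bar W^{-4}$. We follow the reflection argument of \cite{CP}.

Let $Z(s,t)$ be the partition function without the bond, with $\phi_{x}=s$ and
$\phi_{y}=t$. Suppose that $s\cdot t>s'\cdot t$, and let $R$ be the reflection
exchanging $s$ and $s'$. Then $s$ and $t$ lie on the same side of its mirror. Fix
the unordered pairs $\{\phi_{u},R\phi_{u}\}$ at all sites. Since $W$ is monotone,
the sides on which the spins lie form a ferromagnetic Ising model, possibly with
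infinite couplings. Griffiths' first inequality gives $Z(s,t)\geq Z(s',t)$. Thus
$Z(s,t)$ and $W(s,t)$ are both non-decreasing in $s\cdot t$, and Chebyshev's
integral inequality proves the claim.

\emph{Limits.} The bound (\ref{tame}) passes to weak limits. It also upgrades weak
convergence to convergence on bounded measurable local functions, so the DLR
equations pass to the limit as well. \ \rule{0.5em}{0.5em}

\subsection{The constrained model: proof of Theorem \ref{constr}}

The group $SO(N)$ is semisimple for $N\geq3$. The first claim follows from
Theorems \ref{main} and \ref{states}(d), with $F=\phi_{x}$.

For the second claim, use the Ising model of the previous subsection, for the
reflection in the equator. Two neighbours in opposite hemispheres differ by an
angle at least the sum of their absolute latitudes. Hence a polar site has infinite
coupling to each of its neighbours. Diagonally adjacent sites have a common
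neighbour, so all sites of a polar $*$-path carry the same sign.

The event that $x$ and $y$ are joined by such a path depends only on the absolute
latitudes. Off this event, the conditional correlation of the two signs is
non-negative. Therefore, in finite volume, for any fixed box $\Lambda$ in the
domain,
\[
\sin^{2}\theta\;\mathbb{P}(x\text{ and }y\text{ are joined by a polar $*$-path in }
\Lambda)\leq\langle\phi_{x}^{1}\phi_{y}^{1}\rangle.
\]
Pass to the thermodynamic limit, let $\Lambda\uparrow\Z^{2}$, and apply
Theorem~\ref{main} to the right side.

If the non-polar sites do not percolate, then every $\Lambda_{n}$ is surrounded by
a polar $*$-circuit. Such a circuit joins $(u,0)$ to $(-u',0)$ for some $u,u'>n$.
This has probability at most $C\sum_{u,u'>n}e^{-c(u+u')}$, which tends to zero.
\ \rule{0.5em}{0.5em}

\subsection{Invariance: proof of Theorem \ref{abelian}}\label{s:ab}

We use the notation of Subsection~\ref{s:sing}, with $Q^{*}=\Lambda_{n}$ and $n$
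large. Let $g=e^{X}\in G$, and let $F$ be a bounded function of the spins in a
finite set $V$. Put
\[
f(x)=\min\Big(1,\ \max\Big(0,\ 2-\frac{2\log(1+\|x\|)}{\log n}\Big)\Big).
\]
Then $e^{fX}\in\Gamma_{Q^{*}}$, and
\[
\operatorname{osc}_{z}f\leq\frac{CR_{z}^{2}}{(1+\|z\|)\log n}.
\]
Lemma~\ref{mom} for a single plaquette holds for every $\ell$, so
$\langle\chi_{z}^{2}R_{z}^{4}\rangle\leq C$. By integration by parts and
(\ref{second}), with $C$ depending on $X$,
\[
\big\langle(D_{f}^{X}\log\Psi_{Q^{*}})^{2}\big\rangle
\leq\frac{C}{\log^{2}n}\sum_{z\subset Q^{*}}\frac1{(1+\|z\|)^{2}}\leq\frac{C}{\log n}.
\]
As in the proof of Lemma~\ref{peierls}, this bounds the mean squared Hellinger
distance between the law (\ref{orbit}) and its image under $e^{fX}$. Hence
\[
|\langle F(e^{fX}\phi)\rangle-\langle F\rangle|\leq C\|F\|_{\infty}(\log n)^{-1/2}.
\]
By Lemma~\ref{mom}, with probability tending to one, $f=1$ at the roots of all
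clusters meeting $V$. On that event $F(e^{fX}\phi)=F(g\phi)$. Letting $n\to\infty$
gives $\langle F(g\,\cdot)\rangle=\langle F\rangle$. \ \rule{0.5em}{0.5em}

\begin{thebibliography}{FILS}

\bibitem[A]{A} M.~Aizenman, On the slow decay of $O(2)$ correlations in the absence
of topological excitations: remark on the Patrascioiu--Seiler model,
\emph{J. Stat. Phys.} \textbf{77} (1994), 351--359.

\bibitem[BD]{BD} T.~Br\"ocker and T.~tom Dieck, \emph{Representations of Compact Lie
Groups}, Springer, 1985.

\bibitem[Bi]{Bi} M.~Biskup, Reflection positivity and phase transitions in lattice
spin models, in \emph{Lecture Notes in Math.} \textbf{1970}, Springer, 2009, 1--86.

\bibitem[BM]{BM} J.~van den Berg and C.~Maes, Disagreement percolation in the study
of Markov fields, \emph{Ann. Probab.} \textbf{22} (1994), 749--763.

\bibitem[CP]{CP} O.~Cohen-Alloro and R.~Peled, Rarity of extremal edges in random
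surfaces and other theoretical applications of cluster algorithms,
\emph{Ann. Appl. Probab.} \textbf{30} (2020), 2439--2464.

\bibitem[DHY]{DHY} J.~Ding, F.~Huang and P.~Yang, Exponential decay for the
two-dimensional Heisenberg model, arXiv:2611.04908.

\bibitem[DS]{DS} R.~L.~Dobrushin and S.~B.~Shlosman, Absence of breakdown of
continuous symmetry in two-dimensional models of statistical physics,
\emph{Comm. Math. Phys.} \textbf{42} (1975), 31--40.

\bibitem[ES]{ES} A.~C.~D.~van Enter and S.~B.~Shlosman, First-order transitions for
$n$-vector models in two and more dimensions: rigorous proof,
\emph{Phys. Rev. Lett.} \textbf{89} (2002), 285702.

\bibitem[Fi]{Fi} H.~Finner, A generalization of H\"older's inequality and some
probability inequalities, \emph{Ann. Probab.} \textbf{20} (1992), 1893--1901.

\bibitem[FILS]{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, Phase
transitions and reflection positivity I, \emph{Comm. Math. Phys.} \textbf{62}
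(1978), 1--34.

\bibitem[FS]{FS} J.~Fr\"ohlich and T.~Spencer, The Kosterlitz--Thouless transition in
two-dimensional abelian spin systems and the Coulomb gas,
\emph{Comm. Math. Phys.} \textbf{81} (1981), 527--602.

\bibitem[ISV]{ISV} D.~Ioffe, S.~Shlosman and Y.~Velenik, 2D models of statistical
physics with continuous symmetry: the case of singular interactions,
\emph{Comm. Math. Phys.} \textbf{226} (2002), 433--454.

\bibitem[MP]{MP} P.~Mi\l o\'s and R.~Peled, Delocalization of two-dimensional random
surfaces with hard-core constraints, \emph{Comm. Math. Phys.} \textbf{340} (2015),
1--46.

\bibitem[MS]{MS} O.~A.~McBryan and T.~Spencer, On the decay of correlations in
$SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} \textbf{53} (1977),
299--302.

\bibitem[MW]{MW} N.~D.~Mermin and H.~Wagner, Absence of ferromagnetism or
antiferromagnetism in one- or two-dimensional isotropic Heisenberg models,
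\emph{Phys. Rev. Lett.} \textbf{17} (1966), 1133--1136.

\bibitem[OAI]{OAI} OpenAI, Exponential decay in two-dimensional classical $O(n)$
models, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Os]{Os} M.~Oshikawa, Faster-than-power-law decay of order parameter
correlations in the two-dimensional RP$^{2}$ model: a rigorous result by
vibe-proving, arXiv:2610.41256.

\bibitem[Po]{Po} A.~M.~Polyakov, Interaction of Goldstone particles in two
dimensions. Applications to ferromagnets and massive Yang--Mills fields,
\emph{Phys. Lett. B} \textbf{59} (1975), 79--81.

\bibitem[PS1]{PS1} A.~Patrascioiu and E.~Seiler, Phase structure of two-dimensional
spin models and percolation, \emph{J. Stat. Phys.} \textbf{69} (1992), 573--595.

\bibitem[PS2]{PS2} A.~Patrascioiu and E.~Seiler, Percolation and the existence of a
soft phase in the classical Heisenberg model, \emph{J. Stat. Phys.} \textbf{106}
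(2002), 811--826.

\end{thebibliography}

\end{document}
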